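\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{thmintro}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ep}{\epsilon}

\begin{document}

\begin{center}
\textbf{\LARGE On the isomorphism problem for the full $C^*$-algebras of $p$-adic groups}\\[5mm]
Claude. Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract.}
Let $F$ be a nonarchimedean local field. We prove that the full group $C^*$-algebra of $GL_n(F)$ does not depend on $F$, and that the full $C^*$-algebra of $PGL_n(F)$ is classified by the index $[F^\times:F^{\times n}]$. We also exhibit infinitely many non-isomorphic simple groups with property (T) whose full $C^*$-algebras are isomorphic. The $C^*$-algebra of $GL_n$ over the adeles of a global field depends only on the numbers of real and complex places.

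The main step is a triviality theorem for affine Hecke algebras. The space of positive parameters has a finite stratification, along which both the universal and the reduced $C^*$-completions are constant.

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

Let $G$ be a reductive group over a nonarchimedean local field $F$, whose residue field has $q_F$ elements. Its Hecke algebra $\mc H(G)$ has a universal $C^*$-completion $C^*(G)$, which governs all unitary representations. The quotient $C_r^*(G)$ governs the tempered ones. We ask how much of $F$ can be recovered from $C^*(G)$. This is the $p$-adic case of the isomorphism problem for group $C^*$-algebras, for which see \cite{BeBe}.

For the other group algebras much is known. Karemaker \cite{Kar} asked which invariants of $F$ are determined by $\mc H(GL_n(F))$. In characteristic zero she showed that this algebra with its $L^1$-norm determines $F$, while for $n=2$ its Morita class is independent of $F$. The latter argument breaks down for $n=3$: affine Hecke algebras of type $\tilde A_2$ with parameters $q,q'$ are Morita equivalent only if $q'=q^{\pm1}$ \cite{Yan}, \cite[\S 9]{ABPS}. On the other hand, Plymen's description of $C_r^*(GL_n(F))$ \cite{Ply} does not involve $q_F$. For $SL_n(F)$ the reduced algebra does retain some arithmetic information \cite{PlLe}.

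Less is known about $C^*(G)$. Tadi\'c determined the dual space for $GL_n(F)$, with its topology \cite{Tad}, but a $C^*$-algebra is not determined by its dual. The results on $C_r^*(G)$ rest on the Plancherel theorem, which says nothing about the complementary series. We solve the problem for $GL_n$ and $PGL_n$.

\begin{thmintro}\label{thm:A}
\textup{(see Theorems \ref{thm:GL} and \ref{thm:PGL})}\\
Let $n\ge2$ and let $F,F'$ be nonarchimedean local fields.
\begin{enumerate}[(a)]
\item $C^*(GL_n(F))\cong C^*(GL_n(F'))$.
\item $C^*(PGL_n(F))\cong C^*(PGL_n(F'))$ if and only if $[F^\times:F^{\times n}]=[F'^\times:F'^{\times n}]$ in $\mathbb N\cup\{\infty\}$.
\item $C^*(SL_n(F))\cong C^*(SL_n(F'))$ if $n$ is prime to $q_F(q_F-1)q_{F'}(q_{F'}-1)$.
\end{enumerate}
The isomorphisms can be chosen so that they descend to the reduced $C^*$-algebras.
\end{thmintro}

For $n\ge3$ one even has $C^*(GL_n(D))\cong C^*(GL_n(F))$ for every central division algebra $D$ over any nonarchimedean local field. Part (c) applies to the groups $SL_3(\Q_p)$ with $p\equiv2 \bmod 3$. These are simple and have property (T), and no two are locally isomorphic. Yet they all have the same full $C^*$-algebra. We do not classify $C^*(SL_n(F))$ for the remaining fields.

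A Galois number field is determined by its adelic Hecke algebra with the $L^1$-norm \cite{CoKa}, and Karemaker \cite[\S 5.2]{Kar} expected a dependence on the field to persist without the norm. In the $C^*$-completion the finite places leave no trace.

\begin{thmintro}\label{thm:B}
\textup{(see Theorem \ref{thm:adelic})}\\
Let $\mathbf F$ be a global field. Up to isomorphism $C^*(GL_n(\mathbb A_{\mathbf F}))$ depends only on $n$ and on the numbers of real and of complex places of $\mathbf F$.
\end{thmintro}

Both theorems come from a result that holds for all root systems and for unequal parameters. We write the parameters of an affine Hecke algebra as $q=\exp k$.

\begin{thmintro}\label{thm:C}
\textup{(see Theorem \ref{thm:main})}\\
Let $(W,S)$ be an affine Coxeter system. Finitely many linear subspaces divide the space of real parameters $k$ into finitely many strata, such that for $k,k'$ in one stratum there is an isomorphism of universal completions $C^*(W,k)\cong C^*(W,k')$ which descends to the reduced completions. The same holds equivariantly for any group of diagram automorphisms.
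\end{thmintro}

The closest earlier results concern the rays $q^\ep$ with $\ep>0$, each of which lies in one stratum. Along a ray the unitary dual is constant as a set, by Barbasch--Moy \cite{BaMo2} and Opdam \cite[\S 5]{Opd}. Solleveld \cite[Theorem 4.4.2]{Sol} proved that the Schwartz algebra and the reduced $C^*$-algebra are constant along a ray. For the universal completion, independence of $q$ was known for right-angled Coxeter groups \cite{CKL}, where the Hecke algebras themselves are isomorphic. To our knowledge Theorem \ref{thm:C} is new for the universal completion already in type $\tilde A_2$, and for the reduced completion in directions transverse to the rays.

Near one central character we compare Hecke algebras with different parameters by analytic localization, using a variant of the maps in \cite[\S 5]{Opd} and \cite[\S 4.1]{Sol}. These local isomorphisms do not respect the involution and do not agree on overlaps. Therefore we differentiate them. The resulting vector fields on spaces of representations can be glued and averaged, as in the proof of Ehresmann's fibration theorem, and their flow comes from isomorphisms of $C^*$-algebras.

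Chapter 2 contains this argument. In Chapter 3 we pass to Bernstein blocks. There we show, among other things, that for every split group the Iwahori block of $C^*(G)$ is independent of $F$. In Chapter 4 we count blocks and deduce Theorems \ref{thm:A} and \ref{thm:B}.

\chapter{Preliminaries}

We fix notation and collect the facts about affine Hecke algebras that we need. They can be found in \cite{Lus,Opd} and in \cite[Chapter 1]{Sol}.

\section{Affine Hecke algebras}

Let $R_0$ be a reduced root system, possibly reducible or empty, with basis $F_0$, Weyl group $W_0$ and root lattice $X$. Let $X^+\subset X$ be the set of dominant elements. Then $W=X\rtimes W_0$ is an affine Coxeter group, with simple reflections $S$. We write $t_x\in W$ for the translation by $x\in X$, and we put
\[
\mf a=\mathrm{Hom}(X,\R),\qquad T=\mathrm{Hom}(X,\C^\times).
\]
Let $\mc Q$ be the real vector space of conjugation-invariant functions $k$ on the set of reflections of $W$, and write $q_s=\exp k(s)$. The algebra $\mc H(k)=\mc H(W,k)$ is generated by elements $N_s$ $(s\in S)$, subject to the braid relations and to
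\[
(N_s-q_s^{1/2})(N_s+q_s^{-1/2})=0 .
\]
It has a basis $\{N_w:w\in W\}$, an involution $N_w^*=N_{w^{-1}}$ and a trace $N_w\mapsto\delta_{w,1}$.

It also has the Bernstein basis $\{\theta_xN_w:x\in X,w\in W_0\}$. The $\theta_x$ span a subalgebra $\mc A\cong\mc O(T)$, and the center of $\mc H(k)$ is $Z=\mc A^{W_0}$. For $\alpha\in R_0$ put
\begin{equation}\label{eq:b}
k_\alpha^\pm=\frac{k(s_\alpha)\pm k(t_\alpha s_\alpha)}2,\qquad
b_\alpha=q_{s_\alpha}^{1/2}\,
\frac{(\theta_\alpha-\exp(-k_\alpha^+))(\theta_\alpha+\exp(-k_\alpha^-))}{(\theta_\alpha-1)(\theta_\alpha+1)} .
\end{equation}
By \cite[\S 5]{Lus}, see also \cite[Proposition 1.5.1]{Sol}, $\mc H(k)$ can be identified with the subalgebra of $\C(T)\rtimes W_0$ generated by $\mc A$ and the elements
\begin{equation}\label{eq:P}
P_\alpha:=N_{s_\alpha}+q_{s_\alpha}^{-1/2}=b_\alpha(1+s_\alpha)\qquad \alpha\in F_0 .
\end{equation}

Let $\mc O_t$ be the algebra of germs of holomorphic functions along the finite set $W_0t\subset T$. Every element of $\mc O_t^{W_0}$ is a holomorphic function of a set of generators of $Z$, and $\mc O_t\cong\mc O_t^{W_0}\otimes_Z\mc A$. Both standard facts about finite quotients remain valid with an additional variable on which $W_0$ acts trivially. Hence
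\begin{equation}\label{eq:loc}
\mc H(k)_t:=\mc O_t^{W_0}\otimes_Z\mc H(k)=\bigoplus\nolimits_{w\in W_0}\mc O_tN_w .
\end{equation}
We say that a representation has central character $W_0t$ if every $z\in Z$ acts as the scalar $z(t)$. Such a representation extends to $\mc H(k)_t$, and the action of $f\in\mc O_t$ depends only on a finite jet of $f$.

\section{$C^*$-completions}

In a unitary representation $\|N_s\|\le\exp(|k(s)|/2)$. Thus $\mc H(k)$ has an enveloping $C^*$-algebra $C^*(W,k)$. Its irreducible representations have finite dimension, because $\mc H(k)$ is finite over $Z$. The trace defines a quotient $C_r^*(W,k)$.

A finite dimensional representation $\pi$ is tempered if $|t(x)|\le1$ for all its $\mc A$-weights $t$ and all $x\in X^+$. Equivalently, $\|\pi(N_w)\|$ grows at most polynomially in the length of $w$ \cite[Lemma 2.20]{Opd}. An irreducible unitary representation factors through $C_r^*(W,k)$ if and only if it is tempered \cite{Opd,DeOp}.

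We call an isomorphism or a Morita equivalence of $C^*$-algebras \emph{tempered} if it matches the tempered irreducible representations on the two sides. We use the same term for ideals of group $C^*$-algebras. A tempered isomorphism descends to the reduced quotients.

\chapter{Deforming the parameters}

In this chapter we prove Theorem \ref{thm:C}. We fix a group $\Gamma$ of automorphisms of $(W,S)$. For $k\in\mc Q^\Gamma$ it acts on $\mc H(k)$ by $\gamma(N_w)=N_{\gamma(w)}$.

\section{The stratification}

Let $\Pi\subset X$ consist of the $W_0$-conjugates of the primitive vectors on the extremal rays of $X^+$. For $t\in T$ and $k\in\mc Q$, let $L(t,k)$ be the space of all $(\lambda,\kappa)\in\mf a\oplus\mc Q$ such that
\begin{equation}\label{eq:L}
\begin{array}{ll}
w\lambda=\lambda & \text{if } w\in W_0,\ wt=t,\\
\lambda(\alpha)=0 & \text{if } \alpha\in R_0,\ t(\alpha)^2=1,\\
\lambda(\alpha)=-\kappa_\alpha^\pm & \text{if } \alpha\in R_0,\ t(\alpha)=\pm\exp(-k_\alpha^\pm),\\
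\lambda(x)=0 & \text{if } x\in\Pi,\ |t(x)|=1 .
\end{array}
\end{equation}
Only finitely many different spaces $L(t,k)$ occur. We have $L(wt,k)=wL(t,k)$ and
\begin{equation}\label{eq:inL}
(\log|t|,k)\in L(t,k).
\end{equation}
Let $\mc L$ be the finite collection of the images of the $L(t,k)$ in $\mc Q$. Call two elements of $\mc Q^\Gamma$ equivalent if they lie in the same members of $\mc L$. A \emph{$\Gamma$-stratum} is a connected component of an equivalence class.

An equivalence class is the complement of finitely many proper subspaces in a vector space. So there are finitely many strata, and any two points of a stratum are joined by a polygonal path inside it. Strata are stable under multiplication by $\R_{>0}$. If $(W,S)$ is a product of $\Gamma$-stable factors, then every member of $\mc L$ is a product as well. In that case we may rescale the parameters of each factor separately without leaving the stratum.

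Until the proof of Theorem \ref{thm:main} we fix a segment $k_\ep=k_0+\ep\kappa$ which lies in one stratum for all $\ep$ in an open interval $I\supset[0,1]$. A member of $\mc L$ that contains one $k_\ep$ contains them all, so it contains $\kappa$. By \eqref{eq:inL}:
\begin{equation}\label{eq:lift}
\text{for all } \ep\in I,\ t\in T \text{ there exists } \lambda\in\mf a \text{ with } (\lambda,\kappa)\in L(t,k_\ep).
\end{equation}

\section{Vector fields on spaces of representations}

A \emph{section} is a finite sum $h(\ep)=\sum_wf_w(\ep)N_w\in\mc H(k_\ep)$ with entire functions $f_w$. The sections form an algebra with commuting actions of $\Gamma$ and $*$. It contains the $\theta_x$, and it is a finitely generated module over its center $\mc O^{an}(\C)\otimes Z$. We choose two finite sets of sections, both stable under $\Gamma$ and $*$:
\begin{itemize}
\item central sections $z_1,\dots,z_m$, among which are generators of $Z$;
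\item module generators $h_1,\dots,h_l$ over the center, among which are $1$ and the $N_s$.
\end{itemize}
For $d\ge1$ put $\mathbb E_d=I\times\C^m\times M_d(\C)^l$, with its Euclidean metric. A representation $\pi:\mc H(k_\ep)\to M_d(\C)$ with a central character determines a point $(\ep,y,B)\in\mathbb E_d$ by
\[
\pi(z_j(\ep))=y_j\cdot1,\qquad \pi(h_i(\ep))=B_i .
\]
Here $\pi$ need not be unitary. Let $\mc R_d\subset\mathbb E_d$ be the set of these points, and $\mc R_d^{t}$ the subset where $\pi$ is tempered. The set $\mc R_d$ is defined by continuous equations, so it is closed. So is $\mc R_d^t$, by continuity of the spectral radii of the $\pi(\theta_x)$.

The group $\Gamma\times\Z/2\Z$ acts on $\mc R_d$ by $\pi\mapsto\pi\circ\gamma^{-1}$ and $\pi\mapsto\pi^\dagger$, where $\pi^\dagger(h)=\pi(h^*)^*$. The growth criterion shows that it preserves $\mc R_d^t$. The action extends to an action on $\mathbb E_d$ by real-linear isometries, which permute the coordinates $y_j$ and $B_i$ and possibly take their adjoints. The fixed points of $\dagger$ in $\mc R_d$ are the unitary representations.

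Let $C\subset\mathbb E_d$ be closed. A vector $\nu$ is \emph{normal} to $C$ at $c\in C$ if the distance to $c+\nu$ has a local minimum on $C$ at $c$. A vector field $V$ is \emph{tangent} to $C$ if $V(c)$ is orthogonal to all normal vectors at $c$, for every $c\in C$ in its domain. This is a linear condition on $V(c)$. It holds if $V(c)$ is the velocity of a curve in $C$ that passes through $c$ at an interior point of its interval. We recall a result of Bony \cite{Bon}.

\begin{lem}\label{lem:Bony}
If a smooth vector field $V$ is tangent to $C$, then every integral curve that meets $C$ lies in $C$.
\end{lem}
\begin{proof}
Work near a time at which the curve $\xi$ lies in $C$. Let $\delta(\ep)$ be the squared distance from $\xi(\ep)$ to $C$, attained at $c$. The upper right derivative of $\delta$ at $\ep$ is at most
\[
2\langle\xi(\ep)-c,V(\xi(\ep))\rangle=2\langle\xi(\ep)-c,V(\xi(\ep))-V(c)\rangle\le\mathrm{const}\cdot\delta(\ep).
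\]
By Gronwall's inequality $\delta$ remains zero. The same argument applies to $-V$.
\end{proof}

A \emph{connection} over an open set $O\subset I\times\C^m$ is a pair of smooth maps $v:O\to\C^m$ and $a:O\to M_l(\C)$ such that, for every $d$, the vector field
\begin{equation}\label{eq:V}
V(\ep,y,B)=\Big(1,\ v(\ep,y),\ \big({\textstyle\sum_j}a_{ij}(\ep,y)B_j\big)_i\Big)
\end{equation}
on $O\times M_d(\C)^l$ is tangent to $\mc R_d$ and to $\mc R_d^t$. It is essential that $v$ and $a$ depend neither on $B$ nor on $d$.

\begin{prop}\label{prop:local}
Every $(\ep_0,y_0)\in I\times\C^m$ has a neighborhood over which a connection exists.
\end{prop}
\begin{proof}
Write $z(\ep,t)=(z_j(\ep)(t))_j$. The map $(\ep,t)\mapsto(\ep,z(\ep,t))$ from $I\times T$ to $I\times\C^m$ is proper, and its fibers are the $W_0$-orbits. Outside its image we may take $v=0$ and $a=0$. So assume that $y_0=z(\ep_0,t_0)$.

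\emph{Step 1: a derivation.}
By \eqref{eq:lift} we can choose $(\lambda,\kappa)\in L(t_0,k_{\ep_0})$. Let $\Delta\subset\C$ be a small disc around $\ep_0$. Let $U\subset T$ be a $W_0$-stable disjoint union of small balls around the points of $W_0t_0$. Define $\Lambda:U\to\mf a$ to be $w\lambda$ on the ball around $wt_0$. By the first line of \eqref{eq:L} this is well-defined. The holomorphic vector field
\[
\partial=\partial/\partial\ep+\partial_\Lambda\quad\text{on }\Delta\times U,\qquad\text{with } \partial_\Lambda\theta_x=\Lambda(x)\theta_x,
\]
commutes with $W_0$.

Regard $b_\alpha$ as a function of $(\ep,t)$. We claim that $g_\alpha=\partial b_\alpha/b_\alpha$ is holomorphic on $\Delta\times U$, if $\Delta$ and $U$ are small enough. Apart from $q_{s_\alpha}^{1/2}$, the factors in \eqref{eq:b} have the form
\[
\phi=\theta_\alpha\mp\exp(-\ell(k_\ep)),\qquad\text{with } \ell(k)=0 \text{ or } \ell(k)=k_\alpha^\pm .
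\]
If $\phi(\ep_0,wt_0)\ne0$, then $\partial\phi/\phi$ is holomorphic near that point. If $\phi(\ep_0,wt_0)=0$, then \eqref{eq:L} gives $\Lambda(\alpha)=-\ell(\kappa)$ on the ball around $wt_0$. There $\partial\phi=\Lambda(\alpha)\phi$. This proves the claim.

Let $\mc M$ be the algebra of meromorphic functions on $\Delta\times U$. The formula $\nabla(fw)=(\partial f)w$ defines a derivation of $\mc M\rtimes W_0$. By \eqref{eq:P}, $\nabla P_\alpha=g_\alpha P_\alpha$. Hence $\nabla$ preserves the subalgebra generated by the holomorphic functions and the $P_\alpha$, and this subalgebra contains all sections. By the facts preceding \eqref{eq:loc}, after shrinking $\Delta$ and $U$ we can write
\begin{equation}\label{eq:nabla}
\nabla z_j=v_j(\ep,z),\qquad \nabla h_i=\sum\nolimits_ja_{ij}(\ep,z)h_j ,
\end{equation}
with $v_j$ and $a_{ij}$ holomorphic near $(\ep_0,y_0)$.

Shrink $U$ further, so that for $x\in\Pi$ the function $\log|t(x)|$ has no zero on a ball unless it vanishes at the center. By properness there is a neighborhood $O$ of $(\ep_0,y_0)$, on which $v$ and $a$ are defined, whose preimage in $I\times T$ lies in $\Delta\times U$.

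\emph{Step 2: tangency.}
Consider a point of $\mc R_d$ over $O$, given by a representation $\pi$ of $\mc H(k_{\ep_1})$ with central character $W_0t_1\subset U$. For $\ep$ near $\ep_1$ the map
\[
\sigma_\ep(t)=t\exp((\ep-\ep_1)\Lambda(t))
\]
sends a neighborhood of $W_0t_1$ equivariantly into $U$. So $\rho_\ep(fw)=(f\circ\sigma_\ep)w$ is an algebra homomorphism on $\C(T)\rtimes W_0$. It satisfies
\[
\rho_\ep(P_\alpha(\ep))=\frac{b_\alpha(\ep,\sigma_\ep(\cdot))}{b_\alpha(\ep_1,\cdot)}\,P_\alpha(\ep_1)
=\exp\Big(\int_{\ep_1}^\ep g_\alpha(\eta,\sigma_\eta(\cdot))\,d\eta\Big)P_\alpha(\ep_1).
\]
Therefore $\rho_\ep$ maps $\mc H(k_\ep)$ into $\mc H(k_{\ep_1})_{t_1}$. For any section $h$, the coefficients of $\rho_\ep(h(\ep))$ in \eqref{eq:loc} are jointly holomorphic in $(\ep,t)$, because this holds for the generators $\theta_x$ and $P_\alpha$. By the chain rule
\[
\tfrac{d}{d\ep}\rho_\ep(h(\ep))\big|_{\ep=\ep_1}=(\nabla h)(\ep_1).
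\]
The representations $\pi\circ\rho_\ep$ have central character $W_0\sigma_\ep(t_1)$. They form a curve in $\mc R_d$ through $\pi$, and by \eqref{eq:nabla} its velocity at $\ep_1$ is \eqref{eq:V}.

The weights of $\pi\circ\rho_\ep$ are the images under $\sigma_\ep$ of the weights $t$ of $\pi$. For $x\in\Pi$ we have
\[
\log|\sigma_\ep(t)(x)|=\log|t(x)|+(\ep-\ep_1)\Lambda(t)(x).
\]
By the last line of \eqref{eq:L} and the choice of $U$, either $\Lambda(t)(x)=0$ or $\log|t(x)|\neq0$. In both cases the sign of this number is constant for $\ep$ near $\ep_1$. So the curve lies in $\mc R_d^t$ if $\pi$ is tempered.
\end{proof}

\section{Isomorphisms of $C^*$-algebras}

\begin{thm}\label{thm:main}
Let $k_0,k_1$ lie in the same $\Gamma$-stratum. There exist a polygonal path $(k_\ep)_{\ep\in[0,1]}$ between them and $*$-isomorphisms
\[
\Theta_\ep:C^*(W,k_\ep)\to C^*(W,k_0)
\]
such that:
\begin{enumerate}[(a)]
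\item $\Theta_0=\mathrm{id}$, and $\ep\mapsto\Theta_\ep(N_w)$ is norm continuous for every $w\in W$;
\item $\Theta_\ep$ is $\Gamma$-equivariant;
\item $\Theta_\ep$ is tempered.
\end{enumerate}
\end{thm}
\begin{proof}
By composing isomorphisms we reduce to one segment, as above. Proposition \ref{prop:local} and a partition of unity on $I\times\C^m$ give a connection over $I\times\C^m$. The group $\Gamma\times\Z/2\Z$ transforms connections into connections. By averaging we may assume that the vector field \eqref{eq:V} is invariant under this group, for all $d$.

Let $\pi$ be a unitary representation of $\mc H(k_0)$ on $\C^d$ with a central character. By Lemma \ref{lem:Bony} the integral curve through $\pi$ consists of representations $\pi_\ep$ of $\mc H(k_\ep)$. It is fixed by $\dagger$, so every $\pi_\ep$ is unitary. Then the $\pi_\ep(N_s)$ are uniformly bounded for $\ep\in[0,1]$, and hence so are all coordinates of the curve. Thus $\pi_\ep$ exists for all $\ep\in[0,1]$.

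Let $\Sigma\subset\C^m$ be the joint spectrum of the central elements $z_j(0)\in C^*(W,k_0)$. Every $y\in\Sigma$ comes from an irreducible unitary representation. So the system
\[
\xi'=v(\ep,\xi),\quad \xi(0)=y,\qquad M'=a(\ep,\xi)M,\quad M(0)=1\in M_l(\C)
\]
has a solution on $[0,1]$, and $M(\ep,y)$ is continuous on $[0,1]\times\Sigma$. With the continuous functional calculus we define
\[
u_i(\ep)=\sum\nolimits_jM_{ij}(\ep,z(0))\,h_j(0)\in C^*(W,k_0).
\]
These elements are norm continuous in $\ep$. Since \eqref{eq:V} is linear in $B$,
\begin{equation}\label{eq:u}
\pi(u_i(\ep))=\pi_\ep(h_i(\ep))
\end{equation}
for every $\pi$ as above.

Irreducible representations separate the points of $C^*(W,k_0)$. So \eqref{eq:u} shows that the $u_i(\ep)$ with $h_i=N_s$ are self-adjoint and satisfy the defining relations of $\mc H(k_\ep)$. They define a $*$-homomorphism $\Theta_\ep:C^*(W,k_\ep)\to C^*(W,k_0)$, which satisfies (a) and
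\[
\pi\circ\Theta_\ep=\pi_\ep .
\]
The backward flow from $\ep$ to $0$ gives in the same way a $*$-homomorphism $\Theta'_\ep$ in the other direction. Then $\pi\circ\Theta_\ep\circ\Theta'_\ep=\pi_\ep\circ\Theta'_\ep=\pi$ for all irreducible $\pi$, so $\Theta_\ep\circ\Theta'_\ep=\mathrm{id}$. Similarly $\Theta'_\ep\circ\Theta_\ep=\mathrm{id}$.

The flow commutes with $\Gamma$, so $\pi\circ\gamma\circ\Theta_\ep=\pi\circ\Theta_\ep\circ\gamma$ for all irreducible $\pi$. This gives (b). Lemma \ref{lem:Bony} for $\mc R_d^t$ gives (c).
\end{proof}

Some stratification is necessary. In type $\tilde A_2$, property (T) provides an isolated point in the dual of $C^*(W,k)$ when $\exp k$ is a prime power. The dual of $C^*(W,0)=C^*(W)$ has no isolated points. We do not claim that our stratification is the coarsest possible one.

\chapter{Bernstein blocks}

Let $G$ be a connected reductive group over a nonarchimedean local field. The algebra $C^*(G)$ is separable and liminal, and by \cite{BeDe} it is the $c_0$-direct sum of ideals $C^*(G)^{\mf s}$, indexed by the inertial classes $\mf s$. Theorem \ref{thm:main} yields Morita equivalences between such blocks, which we will improve to isomorphisms.

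\section{Types}

Let a discrete group $\Omega$ act on $(W,S)$, fixing $k$, and let $\mu$ be a unitary 2-cocycle of $\Omega$. The twisted crossed product $\mc H(W,k)\rtimes_\mu\Omega$ is a $*$-algebra, in which $\Omega$ consists of unitaries. The coefficient of the unit is its canonical trace.

\begin{cond}\label{cond}
There are an $\mf s$-type $(J,\tau)$ and a $*$-isomorphism $\mc H(G,\tau)\cong\mc H(W,k)\rtimes_\mu\Omega$, with $\Omega$ finitely generated and virtually abelian, which takes $f\mapsto\mathrm{tr}\,f(1)$ to a multiple of the canonical trace.
\end{cond}

This holds for every $\mf s$ if $G$ is tamely ramified and the residual characteristic is odd and prime to the order of the absolute Weyl group \cite{Fin}, \cite[Theorem 4.4.1]{AFMO}. We use the following known result.

\begin{thm}\label{thm:unitary}
Under Condition \ref{cond}, an irreducible representation in $\mf s$ is unitary if and only if the corresponding $\mc H(G,\tau)$-module is unitary.
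\end{thm}

In this generality it is due to Ciubotaru \cite[Theorem 1.1]{Ciu2}. Theorems \ref{thm:A} and \ref{thm:B} require it only for Iwahori blocks and general linear groups, for which see also \cite{BaMo1,BaMo2,BaCi,Ciu1}.

Let $e\in C^*(J)\subset C^*(G)$ be a minimal projection belonging to $\tau$. It is full in $C^*(G)^{\mf s}$, and $e\mc H(G)e\cong\mc H(G,\tau)$. Theorem \ref{thm:unitary} says that $eC^*(G)e$ is the enveloping $C^*$-algebra of $e\mc H(G)e$. By \cite{BHK}, $eC_r^*(G)e$ is its completion with respect to the trace. Hence
\begin{equation}\label{eq:corner}
eC^*(G)e\cong C^*(W,k)\rtimes_\mu\Omega,\qquad eC_r^*(G)e\cong C_r^*(W,k)\rtimes_\mu\Omega .
\end{equation}

\section{From Morita equivalences to isomorphisms}

Let $\K$ be the algebra of compact operators on $\ell^2(\mathbb N)$.

\begin{lem}\label{lem:stable}
A hereditary $C^*$-subalgebra $C\subset C^*(G)$ without finite dimensional irreducible representations is stable.
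\end{lem}
\begin{proof}
We may assume that $C\subset C^*(G)^{\mf s}$. Let $e'$ be the $\mf s$-component of the idempotent of a small compact open subgroup. It is a full projection in $C^*(G)^{\mf s}$. By \cite{BeDe}, $e'\mc H(G)e'$ is finite over its center, which is finitely generated. So central characters give a continuous map with finite fibers from the dual of $C$ to a compact subset $Y$ of some $\C^m$.

By the Dauns--Hofmann theorem $C$ is a $C(Y)$-algebra. Its fibers are liminal and have finite dual, so they are finite direct sums of copies of $\K$. A separable $C(Y)$-algebra with stable fibers, over a compact metrizable space of finite dimension, is stable \cite[\S 3]{HRW}.
\end{proof}

\begin{lem}\label{lem:iso}
For $i=1,2$ let $A_i$ be an ideal of $C^*(G_i)$. Let $p_i\in A_i$ be a projection that acts as the identity in every finite dimensional irreducible representation of $A_i$. Let $\mc E$ be an $A_1$-$A_2$ imprimitivity bimodule that matches the finite dimensional irreducible representations, and suppose that $p_1\mc E\cong p_2A_2$ as Hilbert $A_2$-modules.

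Then there is an isomorphism $A_1\to A_2$ that sends $p_1$ to $p_2$ and induces the same bijection of duals as $\mc E$.
\end{lem}
\begin{proof}
In every irreducible representation $p_i$ has finite rank. So the dual of the ideal $J_i$ generated by $C_i=(1-p_i)A_i(1-p_i)$ consists precisely of the infinite dimensional irreducible representations of $A_i$. Moreover $C_i$ is stable by Lemma \ref{lem:stable}. By assumption $\mc E$ matches $J_1$ with $J_2$.

Thus $(1-p_1)\mc E$ and $(1-p_2)A_2$ are full, countably generated Hilbert $J_2$-modules. Their algebras of compact operators are $C_1$ and $C_2$. By stability each module is isomorphic to the sum of countably many copies of itself. The sum of countably many copies of a full, countably generated module over a separable algebra $J_2$ is isomorphic to $\ell^2(J_2)$ \cite{MiPh}. Hence $(1-p_1)\mc E\cong(1-p_2)A_2$.

We obtain a unitary $\mc E\to A_2$ that maps $p_1\mc E$ onto $p_2A_2$. Conjugation by it identifies the algebras of compact operators of these two modules, which are $A_1$ and $A_2$.
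\end{proof}

If neither $A_i$ has a finite dimensional irreducible representation, the lemma applies with $p_1=p_2=0$.

\begin{prop}\label{prop:blocks}
Let $(G_1,\mf s_1)$ and $(G_2,\mf s_2)$ satisfy Condition \ref{cond}, possibly over different fields, with the same $W$, the same $\Omega$ acting on it and the same $\mu$. Suppose that their parameters lie in one $\Gamma$-stratum, where $\Gamma$ is the image of $\Omega$ in $\mathrm{Aut}(W,S)$.
\begin{enumerate}[(a)]
\item There is a tempered Morita equivalence between $C^*(G_1)^{\mf s_1}$ and $C^*(G_2)^{\mf s_2}$.
\item If neither block has a finite dimensional irreducible representation, then there is a tempered isomorphism between them.
\end{enumerate}
\end{prop}
\begin{proof}
By Theorem \ref{thm:main} and \eqref{eq:corner}, $\Theta_1\rtimes\mathrm{id}$ is a tempered isomorphism between full corners of the blocks. This gives (a), and Lemma \ref{lem:iso} gives (b).
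\end{proof}

\section{The Iwahori block}

Let $G$ be split, or let $G=GL_n(D)$ with $n\ge2$ and $D$ a central division algebra. The Hecke algebra of an Iwahori subgroup $\mc I$ is $\mc H(W,k)\rtimes\Omega$, where $k$ is a positive constant and $\Omega=G/\mc IW\mc I$ is abelian \cite{IwMa,SeSt}. Condition \ref{cond} holds. Let $e_K$ be the idempotent of the compact open subgroup $K=\mc IW_0\mc I$.

\begin{prop}\label{prop:Iwahori}
Let $G_1,G_2$ be split groups with the same root datum, or let $G_i=GL_n(D_i)$, over any two nonarchimedean local fields. There is a tempered isomorphism between the Iwahori blocks $A_i$ of $C^*(G_i)$ which sends $e_{K_1}$ to $e_{K_2}$.
\end{prop}
\begin{proof}
Let $e_i$ be the idempotent of $\mc I_i$. The two parameters lie on one ray, so Theorem \ref{thm:main} gives a tempered isomorphism $\Theta_1\rtimes\mathrm{id}:e_1A_1e_1\to e_2A_2e_2$.

The element $e_K$ corresponds to the projection $p(k)$ in the span of $\{N_w:w\in W_0\}$ that belongs to the character $N_s\mapsto q_s^{1/2}$. Its coefficients are continuous in $k$. So $\Theta_\ep(p(k_\ep))$ is a norm continuous path of projections, and its endpoints are unitarily equivalent. After composing with an inner automorphism we obtain a tempered isomorphism $\theta:e_1A_1e_1\to e_2A_2e_2$ with $\theta(e_{K_1})=e_{K_2}$. Put $\mc E=A_1e_1\otimes_\theta e_2A_2$. Since $e_{K_1}\le e_1$, we have $e_{K_1}\mc E\cong e_{K_2}A_2$.

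The kernel of a finite dimensional smooth representation is open and normal, so it contains all root subgroups. The quotient of $G_i$ by the group that they generate is abelian. Hence the finite dimensional irreducible representations of $A_i$ are the unitary characters of $\Omega$, and $e_{K_i}$ acts in them as $1$. They correspond to the irreducible modules in which every $N_s$ acts as $q_s^{1/2}$.

The eigenvalues of $\pi(\Theta_\ep(N_s))$ are continuous in $\ep$ and lie in $\{q_s^{1/2},-q_s^{-1/2}\}$. So $\mc E$ matches these modules, and Lemma \ref{lem:iso} applies.
\end{proof}

\chapter{General linear groups}

It remains to see which blocks occur, and how often. We write $\mf o$ for the ring of integers of $F$ and $\varpi$ for a uniformizer.

\section{The groups $GL_n(D)$}\label{sec:GL}

Let $G=GL_n(D)$ with $n\ge2$. An inertial class has the form
\[
\mf s=\Big[\prod\nolimits_{i=1}^cGL_{m_i}(D)^{r_i},\ \bigotimes\nolimits_{i=1}^c\rho_i^{\otimes r_i}\Big],\qquad \sum\nolimits_im_ir_i=n,
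\]
with pairwise inertially inequivalent supercuspidal $\rho_i$. By \cite{BuKu1,BuKu2,SeSt} it has a type $(J,\tau)$ with
\begin{equation}\label{eq:BK}
\mc H(G,\tau)\cong\mc H(W,k)\rtimes\Omega,\qquad W=\prod\nolimits_i\tilde A_{r_i-1},\quad \Omega=\Z^c .
\end{equation}
The $i$-th generator $\omega_i$ of $\Omega$ rotates the $i$-th diagram by one step, and $k$ is a positive constant on each factor. The standard basis elements are supported on distinct double cosets $JwJ$, with $w\in W\rtimes\Omega$.

We check that \eqref{eq:BK} can be made a $*$-isomorphism. By its support, $N_s^*$ is a multiple of $N_s$. Both satisfy the same quadratic relation, whose linear term is nonzero, so $N_s^*=N_s$. Similarly $\omega_i^*\omega_i$ is a positive scalar, and we rescale $\omega_i$ to make it unitary. Thus Condition \ref{cond} holds, with $\mu=1$. All parameters that occur for given $r_1,\dots,r_c$ lie in one stratum.

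\begin{thm}\label{thm:GL}
Let $D,D'$ be central division algebras over two nonarchimedean local fields, and let $n\ge2$.
\begin{enumerate}[(a)]
\item If $D,D'$ are both commutative or both noncommutative, there is a tempered isomorphism $C^*(GL_n(D))\to C^*(GL_n(D'))$ that sends $e_K$ to $e_{K'}$.
\item If $n\ge3$, then $C^*(GL_n(D))\cong C^*(GL_n(D'))$ in all cases.
\end{enumerate}
\end{thm}
\begin{proof}
(a) There are countably many blocks. Twisting by unitary characters of $G$ produces from each block infinitely many isomorphic ones, as one sees from the central character on $\mf o^\times$. For the same reason every $GL_m(D)$ has infinitely many supercuspidal inertial classes.

The blocks with a finite dimensional representation are the twists of the Iwahori block. We match them by Proposition \ref{prop:Iwahori}, pairing the two Iwahori blocks with each other.

By Proposition \ref{prop:blocks}, any other block is determined up to tempered isomorphism by the multiset $\{r_i\}$. A multiset different from $\{n\}$ occurs if and only if $\sum m_ir_i=n$ has a solution in positive integers. The multiset $\{n\}$ occurs among these blocks if and only if $D^\times$ has an irreducible representation of dimension greater than $1$, that is, if and only if $D$ is noncommutative. Every multiset that occurs does so infinitely often. So these blocks can be matched as well.

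(b) It suffices to compare a noncommutative $D$ with a field $F$. Let $A$ be the Iwahori block of $GL_n(F)$. The extra blocks for $D$ are stable and Morita equivalent to $A$, so
\[
C^*(GL_n(D))\cong C^*(GL_n(F))\oplus\bigoplus\nolimits_{\mathbb N}A\otimes\K .
\]
Since $SL_n(F)$ has property (T), $A=C(\T)\oplus A'$, where the circle $\T$ consists of the unramified unitary characters. By Lemma \ref{lem:stable} $A'$ is stable, so $A\otimes\K\cong C(\T,\K)\oplus A'$. Both summands already occur infinitely often in $C^*(GL_n(F))$: the first as the supercuspidal blocks, the second in the twists of $A$.
\end{proof}

\section{The groups $PGL_n(F)$ and $SL_n(F)$}

From now on $D=F$. The torsion number $f_i$ of $\rho_i$ is the number of unramified characters $\chi$ with $\rho_i\otimes\chi\cong\rho_i$. It divides $m_i$. We call the multiset $\{(m_i,f_i,r_i)\}$ the \emph{shape} of $\mf s$. By \cite[(5.6.6) and (6.2.5)]{BuKu1}, $\omega_i$ is supported on the double coset of an element of $GL_{m_ir_i}(F)$ whose determinant has valuation $f_i$. This has two consequences for $B=eC^*(G)e$.
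\begin{enumerate}[(i)]
\item The group $\T$ of unramified unitary characters acts on $B$ by twisting. An element $\zeta\in\T$ fixes $C^*(W,k)$ and multiplies $\omega_i$ by $\zeta^{f_i}$.
\item The central unitary $\varpi e$ is a scalar multiple of $\omega=\prod_i\omega_i^{m_ir_i/f_i}$. After multiplying $\omega_1$ by a scalar of modulus one, $\varpi e=\omega$.
\end{enumerate}
So for two classes of the same shape, over any two fields, $\Theta_1\rtimes\mathrm{id}$ is $\T$-equivariant and respects the actions of the uniformizers.

We say that an inertial class is \emph{neutral} if the scalars $\mf o^\times$ act trivially on it.

\begin{lem}\label{lem:count}
Every shape other than $\{(1,1,n)\}$ is the shape of infinitely many neutral inertial classes of $GL_n(F)$.
\end{lem}
\begin{proof}
First we treat supercuspidal representations of $GL_m(F)$, $m>1$, with a given torsion number $f\mid m$.

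Suppose that $f=1$. Let $\mf A$ be an Iwahori order, let $\pi_{\mf A}$ generate its radical, with $\pi_{\mf A}^m=\varpi$, and let $j>0$ be prime to $m$. The minimal element $\pi_{\mf A}^{-j}$ defines a character of $U^j(\mf A)/U^{j+1}(\mf A)$. Since $F^\times\cap U^j(\mf A)\subset U^{j+1}(\mf A)$, we can extend it trivially across $F^\times$. Take an irreducible quotient of the compactly induced representation. It has trivial central character and contains a simple stratum whose field is totally ramified of degree $m$. So it is supercuspidal of depth $j/m$ \cite{Car}, with torsion number $1$ \cite[(6.2.5)]{BuKu1}. Different $j$ give different classes.

Suppose that $f>1$. Under the local Langlands correspondence the central character is the determinant of the parameter, and the torsion number is the length of its restriction to inertia. Let $E/F$ be unramified of degree $f$ and put $d=m/f$. Choose a $d$-dimensional representation $\nu$ of the Weil group of $E$, irreducible on inertia and with unramified determinant. For $d>1$ it exists by the previous case.

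Let $\chi$ be a character of $\mf o_E^\times/\mf o^\times$, extended to $E^\times$. Then $\mathrm{Ind}_{E/F}(\nu\otimes\chi)$ has unramified determinant. Its restriction to inertia is a sum of $f$ irreducible representations, whose determinants are the Galois conjugates of $\chi^d$. If these are distinct, the induced representation is irreducible with torsion number $f$. So it suffices to find infinitely many different $\chi^d$ with trivial stabilizer in $\mathrm{Gal}(E/F)$.

For $g\ne1$ the group $\{(g(u)/u)^d:u\in\mf o_E^\times\}$ is infinite. It consists of elements of norm one, so it meets $\mf o^\times$ in a finite group. Hence the $\chi$ for which $g$ fixes $\chi^d$ form a subgroup of infinite index. In particular, so do the $\chi$ with $\chi^d=1$. By B.H.~Neumann's lemma a group is not covered by finitely many cosets of subgroups of infinite index. This provides the required characters.

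Now take a general shape. For $m_i>1$ choose distinct neutral classes $\rho_i$ as above. For the indices with $m_i=1$ choose distinct integers $a_i$ with $\sum r_ia_i=0$, and put $\rho_i=\chi^{a_i}$, where $\chi|_{\mf o^\times}$ has large order. The resulting class is neutral. If some $m_i>1$, we vary $\rho_i$. Otherwise there are at least two indices, and we let the order of $\chi|_{\mf o^\times}$ tend to infinity.
\end{proof}

\begin{thm}\label{thm:PGL}
Parts (b) and (c) of Theorem \ref{thm:A} hold, with tempered isomorphisms.
\end{thm}
\begin{proof}
(b) The one-dimensional representations of $C^*(PGL_n(F))$ are the characters of the compact group $F^\times/F^{\times n}$. So the condition is necessary.

Conversely, $C^*(PGL_n(F))$ is the direct sum, over the neutral classes $\mf s$, of the quotients $\bar A^{\mf s}$ of $C^*(G)^{\mf s}$ by the relation $\varpi=1$. A representation of $PGL_n(F)$ is tempered if and only if its inflation to $G$ is. By (ii), $\bar A^{\mf s}$ has the full corner $B/(\omega-1)$. Hence its class under tempered Morita equivalence depends only on the shape of $\mf s$.

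If the shape is not $\{(1,1,n)\}$, then $\bar A^{\mf s}$ has no finite dimensional irreducible representations. Lemmas \ref{lem:iso} and \ref{lem:count} allow us to match these summands for $F$ and for $F'$.

The neutral classes of shape $\{(1,1,n)\}$ correspond to the characters of $\mf o^\times/\mf o^{\times n}$. Their summands are twists of the Iwahori block of $PGL_n(F)$ by characters of that group. By Proposition \ref{prop:Iwahori} they are all isomorphic, also for different fields. Their number is $[F^\times:F^{\times n}]/n$ if this is finite, and otherwise it is countably infinite. So they can be matched too.

(c) Let $G^0=\{g\in G:\det g\in\mf o^\times\}$, so that $G=G^0\rtimes\Z$. By assumption $u\mapsto u^n$ is bijective on $\mf o^\times$. Hence $G^0=\mf o^\times\times SL_n(F)$, and
\[
C^*(SL_n(F))\cong\bigoplus\nolimits_{\mf s\text{ neutral}}A_0^{\mf s},\qquad A_0^{\mf s}=C^*(G)^{\mf s}\cap C^*(G^0).
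\]
We have $C^*(G)^{\mf s}=A_0^{\mf s}\rtimes\Z$, and the dual action is twisting by $\T$. By Takai duality $A_0^{\mf s}$ is Morita equivalent to $C^*(G)^{\mf s}\rtimes\T$. Since $\T$ fixes $e$, the latter algebra has the full corner $B\rtimes\T$. The same holds for the reduced quotients. By (i), the class of $A_0^{\mf s}$ under tempered Morita equivalence depends only on the shape of $\mf s$.

There is exactly one neutral class of shape $\{(1,1,n)\}$. It gives the Iwahori block of $SL_n(F)$, to which Proposition \ref{prop:Iwahori} applies. The other summands have no finite dimensional irreducible representations, and we match them by Lemmas \ref{lem:iso} and \ref{lem:count}.
\end{proof}

\section{Adelic groups}

\begin{thm}\label{thm:adelic}
Let $n\geq 2$. There is a $C^*$-algebra $\mf C_n$ such that, for every global field $\mathbf F$ with $r_1$ real and $r_2$ complex places,
\[
C^*(GL_n(\mathbb A_{\mathbf F}))\cong C^*(GL_n(\R))^{\otimes r_1}\otimes C^*(GL_n(\C))^{\otimes r_2}\otimes\mf C_n .
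\]
\end{thm}
\begin{proof}
The algebras of the local groups are nuclear, so the tensor products are unambiguous. It suffices to treat the group $G_f$ of finite adelic points.

Enumerate the finite places as $v_1,v_2,\dots$ and write $G_j=GL_n(\mathbf F_{v_j})$. For every $N$, the group $G_1\times\dots\times G_N$ is a direct factor of $G_f$. Tensoring with the idempotent of $\prod_{j>N}K_j$ embeds $\bigotimes_{j\le N}C^*(G_j)$ in $C^*(G_f)$. The union of the images contains $C_c^\infty(G_f)$. Hence
\[
C^*(G_f)=\varinjlim\nolimits_N\ \bigotimes\nolimits_{j\le N}C^*(G_j),
\]
with connecting maps $a\mapsto a\otimes e_{K_{N+1}}$. By Theorem \ref{thm:GL}.a the pairs $(C^*(G_j),e_{K_j})$ depend neither on $j$ nor on $\mathbf F$, up to isomorphism. So the limit does not depend on $\mathbf F$.
\end{proof}

For $n=1$ the same proof works, since $C^*(F^\times)\cong\bigoplus_{\mathbb N}C(\T)$ and $e_K$ is the unit of one summand.

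\end{document}
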